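\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hW}{\widehat W}
\newcommand{\hg}{\widehat g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Landau damping for $N$ particles:\\ the sharp time scale of mean field fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}

We determine how long $N$ particles with independent initial data follow a Landau damped solution of the Vlasov equation with the optimal accuracy $N^{-1/2+o(1)}$. For potentials with Fourier coefficients of size $|k|^{-p}$, and for every sufficiently regular damped solution whose field is not identically zero, this holds exactly on times $o((\log N)^p)$. The classical barrier $\log N$ is thus crossed, but no power of $N$ is reached: plasma echoes amplify the particle noise by a factor $e^{ct^{1/p}}$. For the Vlasov-Poisson system the time scale is $(\log N)^2$, with no cut-off in dimension one. The proof adapts the resolvent and echo estimates of Grenier, Nguyen and Rodnianski to data with no regularity.

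\section{Introduction}

We consider Newton's equations for $N$ particles on $\TT^d=(\RR/2\pi\ZZ)^d$,
\begin{equation}\label{Newton}
\dot x_j=v_j,\qquad \dot v_j=E^N(t,x_j),\qquad E^N(t,x)=-\frac1N\sum_{i=1}^N\nabla W^N(x-x_i(t)),
\end{equation}
with independent initial data of law $f^0$, together with the Vlasov equation
\begin{equation}\label{Vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla W*\rho,\qquad \rho=\int f\,dv,\qquad f(0)=f^0 .
\end{equation}
The torus has measure one. The potential $W=\sum_{k\ne0}\hW_ke^{ik\cdot x}$ is real and even, and
$$|\hW_k|\le C|k|^{-p}\qquad\text{for some }p\ge2 .$$
Let $P_M$ be the projection on the modes $|k|\le M$. We treat three cases.
\begin{itemize}
\item[(A)] Singular potentials with a cut-off, including Coulomb in any dimension: $W^N=P_MW$, with $M=N^\beta$ and $0<\beta<\frac1{100(d+1)}$.
\item[(B)] Regular potentials: $p>d+3$ and $W^N=W$.
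\item[(C)] The exact one dimensional Coulomb or Newton potential: $d=1$, $p=2$, $\hW_k=\pm k^{-2}$ and $W^N=W$. The force jumps at $0$, where it may take any value between its two limits; any solution of this differential inclusion is allowed (see \cite{Hauray}).
\end{itemize}

Let $g(t,x,v)=f(t,x+vt,v)$, and let $\hg_k(t,\eta)$ be its Fourier transform. We say that $f$ is \emph{Landau damped} if the following two properties hold.
\begin{itemize}
\item $f^0$ is a positive Schwartz probability density and, for some $\gamma\in(0,1]$ and $\lambda_0>0$,
\begin{equation}\label{damped}
|\hg_k(t,\eta)|\le C_0e^{-\lambda_0\la k,\eta\ra^\gamma}\qquad\text{for all }t\ge0 .
\end{equation}
Then $g(t)$ has a limit $g_\infty$ (see Section 2).
\item The final velocity distribution $\mu=\int g_\infty\,dx$ is Penrose stable:
\begin{equation}\label{Penrose}
\inf_{k\ne0,\ \Re\lambda\ge0}\Big|1+|k|^2\hW_k\int_0^\infty e^{-\lambda t}\,t\,\widehat\mu(kt)\,dt\Big|>0 .
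\end{equation}
\end{itemize}
No smallness is assumed. By \cite{MV,BMM,GNR}, these properties hold for all positive Schwartz data that are close enough, in a Gevrey-$\gamma$ norm with $\gamma>1/3$, to an analytic Penrose stable equilibrium. An example is $f^0=(1+\varepsilon\cos x_1)(2\pi)^{-d/2}e^{-|v|^2/2}$, with $\hW\geq0$ and $\varepsilon$ small.

The convergence of \eqref{Newton} to \eqref{Vlasov} goes back to \cite{BH,Dob} for regular forces. It is proved in \cite{Hauray} in case (C), and in \cite{LP} for Coulomb forces on $\RR^3$ with a much weaker cut-off than (A). For regular forces and in case (C), the errors are of size $N^{-1/2}e^{Ct}$, so that the optimal accuracy is known for $t\ll\log N$. The same restriction appears in the sharp correlation estimates of Duerinckx \cite{Due}, who describes their extension to longer times as a major open problem, calling for a relaxation mechanism. Near unstable equilibria the time $\log N$ cannot be improved \cite{HKN}. Powers of $N$ have been reached for the distance to a stable homogeneous state \cite{CR}, for fluctuations around the Gibbs measure \cite{DSR}, and in simplified models \cite{DLB,BLB}. We know of no estimate which follows an inhomogeneous, time dependent solution on the torus beyond $\log N$.

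Landau damping is the obvious candidate for the relaxation mechanism, and we find exactly how much time it gains. Let $(\bar x_j,\bar v_j)$ be the characteristic of \eqref{Vlasov} with the same initial value as $(x_j,v_j)$, and set
$$D_N(T)=\Big(\int_0^T\|E^N(t)-E(t)\|_{H^{-d}}^2\,dt\Big)^{1/2}.$$

\begin{theorem}\label{main}
Let $f$ be Landau damped, and assume {\rm(A)}, {\rm(B)} or {\rm(C)}. There are $c_0,c,C>0$ such that, for any $T=T_N\to\infty$ with $T\le c_0(\log N)^p$, the following hold with probability tending to one.
\begin{enumerate}
\item For all $t\le T$ and all $j$,
$$\|E^N(t)-E(t)\|_{L^\infty}+|x_j-\bar x_j|+|v_j-\bar v_j|\le N^{-2/5}.$$
\item $D_N(T)\le N^{-1/2}e^{CT^{1/p}}$.
\item If $\gamma>1/p$, if $|\hW_k|\ge C^{-1}|k|^{-p}$ for large $k$, and if $E\not\equiv0$, then
$$D_N(T)\ge N^{-1/2}e^{cT^{1/p}} .$$
\end{enumerate}
\end{theorem}

Under the assumptions of (3), since $D_N$ is nondecreasing, we get for any $T_N\to\infty$
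$$D_N(T_N)=N^{-1/2+o(1)}\ \text{ in probability}\quad\Longleftrightarrow\quad T_N=o\big((\log N)^p\big).$$
In cases (A) and (B) we also find $t\le T$ and $|k|\le T$ such that
\begin{equation}\label{cov}
\big|{\rm Cov}\big(e^{-ik\cdot x_1(t)},e^{-ik\cdot x_2(t)}\big)\big|\ge N^{-1}e^{cT^{1/p}} .
\end{equation}
Hence the bound $O(1/N)$ on pair correlations of \cite{Due} cannot be extended to times $(\log N)^p$, even with a constant growing polynomially in time, and however close $f^0$ is to a Maxwellian.

The proof rests on the following points.
\begin{itemize}
\item In \cite{GNR}, the density solves a Volterra equation whose diagonal part has a resolvent bounded pointwise in time, and whose echo kernel is beaten by a slowly decreasing radius of analyticity. Particle noise has no regularity to spend. We keep this scheme, but let the amplitude pay instead, through the weight $e^{-at^{1/p}}$. The pointwise resolvent bound accepts such a weight, both forward and backward in time.
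\item An echo from mode $k+1$ to mode $k$ at time $t$ multiplies the field by about $t|k|^{-p}$, so that about $t^{1/p}$ echoes are amplifying. This mechanism was identified in \cite{MV}, and such cascades were constructed for specially chosen solutions in \cite{Bed,Zil,Luo}. Here they must be found around an arbitrary damped solution.
\item To exclude cancellations, we observe that a cascade of $n$ echoes is a polynomial of degree $n$ in the frequency of its seed. The leading coefficient is explicit, and Chebyshev's extremal theorem provides a frequency that is amplified. The noise contains all frequencies, and so contains this one.
\end{itemize}
We stress two limitations. The lower bound carries the error up to $N^{-1/2+c}$, and not to order one; we do not know when mere weak convergence fails. Also, the Coulomb case needs a cut-off when $d\ge2$.

Section 2 sets up characteristics and norms. Sections 3 and 4 bound the linear response from above and from below. Section 5 returns to the particles.

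\section{Characteristics and norms}

From now on $c,C>0$ may change from line to line; they never depend on $N$, $M$ or $T$. We write $\|\cdot\|$ for the norm of $L^2(\TT^d)$.

Since $\widehat\rho_k(t)=\hg_k(t,kt)$, \eqref{damped} gives $\|E(t)\|_{C^n}\le C_ne^{-ct^\gamma}$ for all $n$. As in \cite{CM}, we label characteristics by their asymptotic data $z=(x,v)$. Namely, we set $X(t,z)=x+vt+\widetilde X(t,z)$, where
$$\widetilde X(t,z)=\int_t^\infty(s-t)E(s,X(s,z))\,ds .$$
This is solved by contraction for large $t$, and then continued down to $t=0$. The maps $\Phi_t=(X,\partial_tX)$ are symplectic diffeomorphisms, and
\begin{equation}\label{flow}
\|\widetilde X(t)\|_{C^n}+\|\partial_t\widetilde X(t)\|_{C^n}\le C_ne^{-ct^\gamma},\qquad f(t)\circ\Phi_t=g_\infty .
\end{equation}
In particular $g_\infty=f^0\circ\Phi_0$ is a positive Schwartz function, and its Fourier transform, which we denote by $\hg_k(\eta)$, obeys \eqref{damped}. The inequality $|\nabla\phi|^2\le2\|\nabla^2\phi\|_\infty\phi$, applied to $\phi=\la v\ra^{d+1}g_\infty$, gives $|\nabla g_\infty|^2/g_\infty\le C\la v\ra^{-d-1}$. Hence
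\begin{equation}\label{Fisher}
\rho(t,x)\le C,\qquad\int\frac{|\nabla_vf|^2}{f}(t,x,v)\,dv\le C\la t\ra^2 .
\end{equation}
Let $J(t,s,z)$ be the derivative of the position at time $t$ with respect to the velocity at time $s$. It is the Green function of $\ddot\Delta=\nabla E(t,X)\Delta$. As $\Phi_s$ is symplectic,
$$J(t,s)=\partial_vX(t)\,\partial_xX(s)^T-\partial_xX(t)\,\partial_vX(s)^T=-J(s,t)^T .$$
Thus $J$ and its time derivatives are $O(\la t\ra+\la s\ra)$, and
\begin{equation}\label{Jfree}
|J(t,s)-(t-s)I|\le C\la t\ra\la s\ra e^{-c\min(t,s)^\gamma}.
\end{equation}

We use three norms. Perturbations $h(z)$ of the law of the labels are measured by
$$\|h\|_*^2=\int|h|^2g_\infty^{-1}\,dz,$$
which is dual to the variance of the noise. Fields are measured on a time interval $I$, one of whose endpoints $t_1\le\infty$ is the starting time, by
\begin{equation}\label{defF}
F[u]^2=\int_I\omega(t)^2\|u(t)\|^2\,dt,\qquad\omega(t)={\rm const}\cdot e^{\mp at^{1/p}} .
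\end{equation}
The sign is such that $\omega$ decreases away from $t_1$. Finally, the profile of an echo is measured at all radii $\lambda$ at once, in the manner of the generator functions of \cite{GNR}, by
$$G[R](\lambda)=\sup_{\xi\in\RR}e^{\lambda|\xi|^\gamma}|R(\xi)| .$$
If $|\Gamma(\xi)|\le C\la\xi\ra e^{-\lambda_0|\xi|^\gamma}$ and $0<\epsilon<\lambda\le\lambda_0/2$, then
\begin{equation}\label{gen}
G[\Gamma*R](\lambda)\le CG[R](\lambda),\qquad G[\xi R](\lambda-\epsilon)\le C\epsilon^{-1/\gamma}G[R](\lambda).
\end{equation}

\section{Linear fluctuations}

In Sections 3 and 4, $\hW_k$ is set to zero for $|k|>M$, for some $M\le\infty$. This preserves \eqref{Penrose}. Fields are gradients, possibly complex valued, and $u_k$ denotes their Fourier coefficients.

\subsection{Equation on the field}

A measure $h$ carried by the characteristics creates the field
$$Y[h]_k(t)=-ik\hW_k\int e^{-ik\cdot X(t,z)}\,h(dz).$$
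A field $u$ acting at time $s$ creates the perturbation $h_{s,u}=-(u\cdot\nabla_vf(s))\circ\Phi_s$, whose integral is zero. For all $t,s\ge0$ we set
$$\cK(t,s)u=Y[h_{s,u}](t).$$
An integration by parts in $v$ gives
\begin{equation}\label{Klag}
(\cK(t,s)u)_k=-\hW_k\,k\otimes k\int e^{-ik\cdot X(t,z)}J(t,s,z)\,u(X(s,z))\,g_\infty(z)\,dz .
\end{equation}
The field $U[h]$ of the linearized Vlasov equation is the solution of
\begin{equation}\label{defU}
U[h](t)=Y[h](t)+\int_0^t\cK(t,s)U[h](s)\,ds .
\end{equation}
We write $Y_\infty$ and $\cK_\infty$ for the operators obtained with the free flow and $g_\infty(x-vt,v)$ in place of $\Phi_t$ and $f$. Explicitly, $Y_\infty[h]_k(t)=-ik\hW_k\widehat h_k(kt)$ and
\begin{equation}\label{Kinf}
(\cK_\infty(t,s)u)_k=-(t-s)\hW_k\,k\otimes k\sum_{l\ne0}\hg_{k-l}(kt-ls)\,u_l .
\end{equation}

\begin{lemma}\label{lem-op}
We have
\begin{equation}\label{bdK}
\|Y[h](t)\|_{H^1}\le C\|h\|_*,\qquad\|h_{s,u}\|_*+\|\cK(t,s)u\|_{H^1}\le C\la s\ra\|u\|,
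\end{equation}
and
\begin{equation}\label{compare}
\begin{aligned}
\|(Y-Y_\infty)[h](t)\|&\le Ce^{-ct^\gamma}\|h\|_*,\\
\|(\cK-\cK_\infty)(t,s)u\|&\le C\la t\ra\la s\ra e^{-c\min(t,s)^\gamma}\|u\| .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
By Cauchy-Schwarz, the image of $h$ under $X(t,\cdot)$ has $L^2$ norm at most $\|\rho(t)\|_\infty^{1/2}\|h\|_*$. Since $|k|^2|\hW_k|\le C$, \eqref{bdK} follows from \eqref{Fisher}.

One derivative is also gained on the input. Using $J(t,s)=-J(s,t)^T$ and integrating by parts in the velocity at time $t$, we get for any vector field $\varphi$
$$\int\varphi(X(t))\cdot J(t,s)\nabla\phi(X(s))\,g_\infty\,dz=-\int\phi(X(s))\,h_{t,\varphi}\,dz=O(\la t\ra\|\varphi\|\|\phi\|).$$
By \eqref{Klag} and duality, $\|\cK(t,s)\nabla\phi\|\le C\la t\ra\|\phi\|$. The same bounds hold for $Y_\infty$ and $\cK_\infty$.

Let $\epsilon=e^{-c\min(t,s)^\gamma}$ and $L\ge1$. The two gains show that $\cK-P_L\cK P_L$ and $\cK_\infty-P_L\cK_\infty P_L$ have norm $O(\la t\ra\la s\ra/L)$. By \eqref{flow}, \eqref{Jfree} and \eqref{Klag}, the matrix $P_L(\cK-\cK_\infty)P_L$ has $O(L^d)$ rows and columns, with entries $O(\la t\ra\la s\ra L\epsilon)$. The choice $L=\epsilon^{-1/(d+2)}$ gives the second line of \eqref{compare}, with a smaller $c$. The first line is obtained in the same way, as $\|h\|_{L^1}\le\|h\|_*$.
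\end{proof}

\subsection{Resolvent estimates}

Since $u_k$ is parallel to $k$, the term $l=k$ of \eqref{Kinf} is $-Q_k(t-s)u_k$, where $Q_k(t)=|k|^2\hW_k\,t\,\widehat\mu(kt)$. The next lemma is the analogue of \cite[Proposition 3.3]{GNR} for a Schwartz function $\mu$.

\begin{lemma}\label{lem-res}
The solution of $K_k+Q_k+Q_k*K_k=0$ on $[0,\infty)$ satisfies $|K_k(t)|\le C|k|\la kt\ra^{-2}$.
\end{lemma}

\begin{proof}
After rescaling time by $|k|$, the kernel is $\hW_k\,t\,\widehat\mu(tk/|k|)$. It vanishes at $t=0$, and it decays rapidly with its derivatives, uniformly in $k$. Its Laplace transform $\widetilde Q$ and the first two derivatives of $\widetilde Q$ are therefore $O(\la\lambda\ra^{-2})$ on $\Re\lambda\ge0$. By \eqref{Penrose}, so are those of $-\widetilde Q/(1+\widetilde Q)$, the transform of the resolvent. We invert on the imaginary axis and integrate by parts twice.
\end{proof}

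\subsection{Bounds on the echoes}

\begin{lemma}\label{lem-echo}
There are $a,C>0$, independent of $I$, such that any solution on $I$ of
$$u(t)=y(t)+\int_{t_1}^t\cK_\infty(t,s)u(s)\,ds$$
with $F[u]<\infty$ satisfies $F[u]\le CF[y]$.
\end{lemma}

\begin{proof}
We invert the terms $l=k$ with the resolvent $K_k$ if $t\ge t_1$, and with $K_{-k}$ if $t\le t_1$. These kernels are bounded in $L^1$, and $\omega$ decreases away from $t_1$, so that the inversion is bounded for the norm $F$. It is then enough to show that the terms $l\ne k$ have norm $O(1/a)$ for $a\ge1$. With the weights included, their kernel is bounded by a constant times
$$C_{k,l}(t,s)=|k|^{2-p}\,r\,e^{-a|t^{1/p}-s^{1/p}|}\,|\hg_m(\zeta)|,\qquad r=|t-s|,\quad m=k-l,\quad\zeta=kt-ls .$$
Put $\tau=\max(t,s)$, $k_+=\max(|k|,|l|)$ and $k_-=\min(|k|,|l|)$, so that $k_+\le2|m|k_-$. By concavity, $|t^{1/p}-s^{1/p}|\ge r\tau^{1/p-1}/p$. With $b=rk_+^{1-p}$, we get
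$$C_{k,l}\le Ck_-|m|^{p-1}|\hg_m(\zeta)|\;b\,e^{-ar\tau^{1/p-1}/p}.$$
Now $\zeta=mt+l(t-s)=ms+k(t-s)$ and $|m|\ge1$, whence $\tau\le|\zeta|+k_+r$. There are two cases.

\medskip\noindent{\bf Case 1: $\tau\le2k_+r$.} Then $r\tau^{1/p-1}\ge b^{1/p}/2$, and $be^{-ab^{1/p}/(2p)}\le Ca^{-p}$.

\medskip\noindent{\bf Case 2: $\tau\le2|\zeta|$.} Then $b\le r$, and $re^{-ar\tau^{1/p-1}/p}\le C\tau^{1-1/p}/a\le C\la\zeta\ra/a$.

\medskip
In both cases \eqref{damped} yields $C_{k,l}\le Ca^{-1}k_-\la m\ra^{-d-1}\la\zeta\ra^{-2}$. Since $\int\la\zeta\ra^{-2}ds\le\pi/|l|$ and $\int\la\zeta\ra^{-2}dt\le\pi/|k|$, Schur's test gives the required norm.
\end{proof}

We fix this $a$, and come back to the true kernel.

\begin{proposition}\label{prop-upper}
Let $T$ be large, $t_1\in[0,T]$, and
\begin{equation}\label{Volterra}
u(t)=y(t)+\int_{t_1}^t\cK(t,s)u(s)\,ds\qquad\text{on }[0,T].
\end{equation}
Then, with $\Lambda(T)=\exp(C(\log T)^{4/\gamma})$, and $s$ ranging between $t_1$ and $t$,
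$$\|u(t)\|\le\Lambda(T)\,\sup_se^{a|t^{1/p}-s^{1/p}|}\|y(s)\| .$$
\end{proposition}

\begin{proof}
Let $I$ be the interval between $t_1$ and $t$, normalize $\omega(t)=1$, and cut $I$ at $t_0=(\log T)^{2/\gamma}$. On $I\cap[t_0,T]$, \eqref{compare} gives $\|\cK-\cK_\infty\|\le T^{-2}$. This difference has norm at most $T^{-1}$ for $F$, and is absorbed in Lemma \ref{lem-echo}. On $I\cap[0,t_0]$ we have $\|\cK\|\le Ct_0$, and Gronwall's lemma loses a factor $e^{Ct_0^2}$. The piece which is traversed first acts on the other as a source, at the cost of a factor $CT^2$. Altogether $F[u]\le CT^2e^{Ct_0^2}F[y]$. Inserting this in \eqref{Volterra} gives the pointwise bound.
\end{proof}

\section{Growth of the echoes}

In this section the assumptions of Theorem \ref{main}(3) are in force. Lowering $\gamma$ if necessary, we assume $1/p<\gamma<1$. Our goal is the following.

\begin{proposition}\label{prop-lower}
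Let $T$ be large and $M\ge T$. There are a mode $|k_*|\le T$, a functional
$$\ell(u)=\int_0^T\vartheta(t)\cdot u_{k_*}(t)\,dt\qquad\text{with }|\vartheta|\le1,$$
and a function $h$ with $\int h=0$ and $\|h\|_*\le1$, such that $|\ell(U[h])|\ge e^{cT^{1/p}}$.
\end{proposition}

\subsection{The final state}

We first check that $g_\infty$ is able to produce echoes. This is a uniqueness statement for the problem with final data; compare \cite{CM,IPWW}.

\begin{lemma}\label{lem-nondeg}
There are $k\ne0$ and $t\ge0$ such that $\hg_k(kt)\ne0$.
\end{lemma}

\begin{proof}
Assume the contrary, and take $M=\infty$. The Vlasov equation reads
$$\partial_t\hg_k(t,\eta)=-i\sum_l(\eta-kt)\cdot E_l(t)\,\hg_{k-l}(t,\eta-lt).$$
With \eqref{damped}, it gives $|\hg_k(s,\eta)-\hg_k(\eta)|\le C\la k\ra^{-d-1}e^{-cs^\gamma}$. Integrating it from $t$ to $\infty$ at $\eta=kt$, we obtain
$$E(t)=\int_\infty^t(\cK_\infty+\cK')(t,s)E(s)\,ds,\qquad\|\cK'(t,s)\|\le Ce^{-cs^\gamma}.$$
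We apply Lemma \ref{lem-echo} on $I=[t_2,\infty)$, with $t_1=\infty$. The norm $F[E]$ is finite because $\gamma>1/p$, and we get $F[E]\le\frac12F[E]$ for large $t_2$. Hence $E=0$ after $t_2$, and then for all times by Gronwall's lemma. This contradicts $E\not\equiv0$.
\end{proof}

There is thus a primitive vector $\theta\in\ZZ^d$ such that the functions
$$\Gamma_m(\xi)=\hg_{-m\theta}(\xi\theta),\qquad m\ge0,$$
do not vanish identically for all $m\ge1$. Let $q\ge1$ be the least index with $\Gamma_q\not\equiv0$. We write $\check R(\alpha)=\int e^{i\alpha\xi}R(\xi)\,d\xi$, and fix $\alpha$ with $\check\Gamma_q(\alpha)\ne0$.

Since $\gamma<1$, there is a nonnegative $\chi\in C_c^\infty(\RR^d)$ with $|\widehat\chi(\eta)|\le Ce^{-\lambda_0|\eta|^\gamma}$, which is positive somewhere on the hyperplane $\theta\cdot v=\alpha$. Then $R^0(\xi)=\widehat\chi(\xi\theta)$ satisfies $\check R^0(\alpha)\neq0$.

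\subsection{The cascade}

Given a large integer $n$, let $j_0=2nq$, $j_1=nq$ and $w_l=|\theta|^2\hW_{l\theta}$. The seed of the cascade is
$$h^0(x,v)=\chi(v)\,e^{i(j_0\theta\cdot x+\eta\theta\cdot v)},\qquad\eta\in\RR .$$
We have $\int h^0=0$, and $\|h^0\|_*\le C$ because $g_\infty>0$.

In terms of $u_k=-ik\hW_k\sigma_k$, the equation $u=Y_\infty[h^0]+\int_{t_1}^t\cK_\infty u$ follows from
\begin{equation}\label{density}
\sigma_k(t)=\widehat h^0_k(kt)-\sum_l\hW_l\,k\cdot l\int_{t_1}^t(t-s)\,\hg_{k-l}(kt-ls)\,\sigma_l(s)\,ds .
\end{equation}
We look for pulses $\sigma_{j\theta}(t)=R_j(jt-\eta)$ with $j_1\le j\le j_0$, all other modes being zero. If $\xi=jt-\eta$ and $\xi'=ls-\eta$, then
$$j(t-s)=(\xi-\xi')+\frac{l-j}l(\eta+\xi').$$
Let us keep only the interactions with $l\geq j$, integrated over $s\in\RR$ if $l>j$ and over $s<t$ if $l=j$. This leads to the definition, for $j=j_0,\dots,j_1$,
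\begin{equation}\label{chain}
\begin{aligned}
R_j+w_j(\xi_+\Gamma_0)*R_j={}&{\bf1}_{j=j_0}R^0\\
&-\sum_{j<l\le j_0}w_l\Big[(\xi\Gamma_{l-j})*R_l+\frac{l-j}l\,\Gamma_{l-j}*\big((\eta+\xi)R_l\big)\Big],
\end{aligned}
\end{equation}
where $\xi_+=\max(\xi,0)$.

\begin{lemma}\label{lem-chain}
There is $A>0$ such that, for all large $n$, some $\eta\in[An^{p+1},2An^{p+1}]$ gives
$$|\check R_{j_1}(\alpha)|\ge e^n,\qquad\max_jG[R_j](\lambda_0/4)\le e^{Cn\log n}.$$
\end{lemma}

\begin{proof}
As $w_j=O(n^{-p})$, the left side of \eqref{chain} is inverted by a Neumann series, using \eqref{gen}. We let the radius decrease along the cascade, taking $\lambda_j=\lambda_0j/(2j_0)$. If $|\eta|\le2An^{p+1}$, then \eqref{gen} gives
$$G[R_j](\lambda_j)\le C+n^C\max_{l>j}G[R_l](\lambda_l).$$
The upper bound follows by induction.

Since $\Gamma_m=0$ for $0<m<q$, \eqref{chain} shows inductively that $R_j$ is a polynomial in $\eta$ of degree at most $(j_0-j)/q$. For $j=j_0-iq$, let $R_j^\sharp$ be the coefficient of $\eta^i$. Only $l=j+q$ contributes to it, and for $i\geq1$
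$$R_j^\sharp+w_j(\xi_+\Gamma_0)*R_j^\sharp=-\frac{q\,w_{j+q}}{j+q}\,\Gamma_q*R^\sharp_{j+q}.$$
We take Fourier transforms at $\alpha$. The multiplier on the left has modulus at most $2$, and $|w_l|\ge cn^{-p}$. Therefore $|\check R^\sharp_{j_1}(\alpha)|\ge(cn^{-p-1})^n$, with $c$ independent of $A$.

By Chebyshev's theorem, a monic polynomial of degree $n$ reaches the modulus $2(L/4)^n$ on any interval of length $L$. With $L=An^{p+1}$, we find $\eta$ such that $|\check R_{j_1}(\alpha)|\ge(cA/4)^n$. It remains to take $A=4e/c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-lower}]
Let $n=\lfloor(T/4A)^{1/p}\rfloor$, let $\eta$ be as in Lemma \ref{lem-chain}, and set
$$T_1=\frac\eta{j_0+1/2},\qquad T_2=\frac\eta{j_1-1/2},\qquad\text{so that}\quad cT\le T_1<T_2\le T .$$
We call \emph{negligible} a quantity of size $O(e^{-cT^\gamma})$. Since $\gamma>1/p$, it stays negligible after multiplication by $e^{Cn\log n}$ or by $e^{CT^{1/p}}$.

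We claim that the pulses solve \eqref{density} on $[T_1,T_2]$, with $t_1=T_1$, up to a negligible error in $\ell^2_k$. The integrand which carries the mode $l\theta$ to the mode $k$ is bounded by
$$e^{Cn\log n}\exp\big(-c|k-l\theta|^\gamma-c|kt-ls\theta|^\gamma-c|ls-\eta|^\gamma\big).$$
It thus suffices to check that $|kt-ls\theta|+|ls-\eta|\ge cT$ on each region that was dropped or added in \eqref{chain}.
\begin{itemize}
\item If $k\notin\ZZ\theta$, the component of $kt$ orthogonal to $\theta$ has size at least $t/|\theta|$.
\item If $k=j\theta$ with $j>l$, and $s\le t$, then $jt-ls\ge t$.
\item If $k=j\theta$ with $j<j_1$, then $\eta-jt\ge T_2/2$.
\item If $k=j\theta$ with $j_1\le j\le l$, we added the times $s<T_1$, where $\eta-ls\ge T_1/2$. When $j<l$ we also added the times $s>t$, where $ls-jt\ge t$.
\end{itemize}
This proves the claim.

Let $u^{\rm app}$ be the field of the pulses. Let $u$ solve \eqref{Volterra} on the whole of $[0,T]$, with $t_1=T_1$ and $y=Y[h^0]$. On $[T_1,T_2]$, both differences in \eqref{compare} are negligible. Hence so is $u-u^{\rm app}$, by Proposition \ref{prop-upper}. We take $k_*=j_1\theta$ and
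$$\ell(u)=\int_{T_1}^{T_2}e^{i\alpha(j_1t-\eta)}\,\frac\theta{|\theta|}\cdot u_{k_*}(t)\,dt .$$
Here $\xi=j_1t-\eta$ covers $[-cT,cT]$. Up to negligible terms, $|\ell(u)|$ therefore equals $|\theta|\,|\hW_{k_*}|\,|\check R_{j_1}(\alpha)|$, and so $|\ell(u)|\ge cn^{-p}e^n$.

It remains to trace $u$ back to time zero. For $t\le T_1$ we have $\eta-j_0t\ge T_1/2$, so that $Y_\infty[h^0]$ is negligible, and $\|Y[h^0](t)\|\le Ce^{-ct^\gamma}$ by \eqref{compare}. Proposition \ref{prop-upper}, now used backward in time, gives
$$\sup_{t\le T_1}\|u(t)\|\le C\Lambda(T)\sup_{s\ge0}e^{as^{1/p}-cs^\gamma}\le C\Lambda(T).$$
By the definition of $\cK$, we have $u=U[h^1]$ with
$$h^1=h^0-\int_0^{T_1}h_{s,u(s)}\,ds .$$
Moreover $\int h^1=0$, and $\|h^1\|_*\le CT^2\Lambda(T)=e^{o(T^{1/p})}$ by \eqref{bdK}. The function $h=h^1/\|h^1\|_*$ has the required properties.
\end{proof}

\section{Nonlinear fluctuations}

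The labels $z_j=\Phi_0^{-1}(x_j(0),v_j(0))$ are independent with law $g_\infty$, and $\bar x_j(t)=X(t,z_j)$. The noise is
$$\nu=\frac1N\sum_j\delta_{z_j}-g_\infty .$$
We use the operators of Section 3 with $M=N^\beta$ in case (A), $M=\infty$ in case (B), and $M=N^{1/300}$ in case (C). For large $N$,
$$S:=1+\sum_{|k|\le M}|k|^3|\hW_k|\le N^{1/100}.$$
We write $T_*=c_0(\log N)^p$, and $P$ for any quantity bounded by a power of $\log N$.

\begin{proposition}\label{prop-nonlin}
If $c_0$ is small enough, then with probability tending to one, assertion {\rm(1)} of Theorem \ref{main} holds on $[0,T_*]$, and
\begin{equation}\label{linapprox}
\sup_{t\le T_*}\|E^N(t)-E(t)-U[\nu](t)\|_{H^{-d}}\le N^{-1/2-c}.
\end{equation}
\end{proposition}

\subsection{Bounds on the particles}

We prove Proposition \ref{prop-nonlin}, first in cases (A) and (B). Let
$$b_k(t)=\int e^{-ik\cdot X(t)}\,d\nu,\qquad b_{k,l}(t,s)=\int e^{-ik\cdot X(t)}J(t,s)\,e^{il\cdot X(s)}\,d\nu .$$
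With probability tending to one, all initial velocities are less than $N$. These functions are then $N^3$-Lipschitz in time for $|k|,|l|\le N$. Hoeffding's inequality, on a time grid with $N^C$ points, gives with probability tending to one
\begin{equation}\label{Hoeffding}
|b_k(t)|+|b_{k,l}(t,s)|\le PN^{-1/2}\qquad\text{for }|k|,|l|\le N,\quad t,s\le T_* .
\end{equation}
Using the trivial bounds for larger modes, we get $|b_k|\le P|k|N^{-1/2}$ and $|b_{k,l}|\le P|k||l|N^{-1/2}$ for all $k,l\ne0$. The rest of the argument is deterministic.

Set $u=P_M(E^N-E)$, $\Delta_j=x_j-\bar x_j$ and
$$\Delta(t)=N^{-1/2}+\max_j\sup_{s\le t}|\Delta_j(s)| .$$
We work as long as $\Delta\le N^{-1/3}$. We have $u_k=-ik\hW_k(\widehat\rho^N_k-\widehat\rho_k)$, where $\widehat\rho_k^N=\frac1N\sum_je^{-ik\cdot x_j}$. Since $|\widehat\rho^N_k-\widehat\rho_k|\le P|k|\Delta$,
\begin{equation}\label{Wiener}
\sum_k|k||u_k|\le PS\Delta .
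\end{equation}
As $E$ is smooth, $\|(1-P_M)E\|_\infty\le N^{-1}\le\Delta^2$. Thus $\ddot\Delta_j=\nabla E(\bar x_j)\Delta_j+u(\bar x_j)+O(PS\Delta^2)$, and
\begin{equation}\label{traj}
\Delta_j(t)=\int_0^tJ(t,s,z_j)\,u(s,\bar x_j(s))\,ds+O(PS\Delta^2).
\end{equation}
We insert \eqref{traj} in the expansion
$$\widehat\rho^N_k-\widehat\rho_k=b_k-\frac iN\sum_jk\cdot\Delta_j\,e^{-ik\cdot\bar x_j}+O(|k|^2\Delta^2).$$
We then replace the average over $j$ by the integral against $g_\infty$. The error is $\sum_lb_{k,l}u_l$, which is controlled by \eqref{Wiener}. In view of \eqref{Klag}, the result is
\begin{equation}\label{closed}
u(t)=Y[\nu](t)+\cR(t)+\int_0^t\cK(t,s)u(s)\,ds,\qquad\|\cR\|_\infty\le PS^2\Delta^2 .
\end{equation}

Let $\Theta=\Lambda(T_*)e^{aT_*^{1/p}}$, and choose $c_0$ so that $\Theta\le N^{1/3600}$. We have $\|Y[\nu]\|_\infty\le PSN^{-1/2}$, and $\|\cK u\|_\infty\le PS\|u\|$ by \eqref{Klag}. Proposition \ref{prop-upper} bounds $\|u\|$, then \eqref{closed} bounds $\|u\|_\infty$, and \eqref{traj} gives
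$$\Delta\le P\Theta S^3(N^{-1/2}+\Delta^2)\le N^{1/20}(N^{-1/2}+\Delta^2).$$
By continuity, $\Delta\le2N^{-9/20}$ up to time $T_*$. Assertion (1) follows from \eqref{Wiener} and the equation for $\ddot\Delta_j$. Finally, Proposition \ref{prop-upper} gives $\|u-U[\nu]\|\le\Theta\sup\|\cR\|\le N^{-3/4}$, which implies \eqref{linapprox}.

\subsection{The Coulomb force in dimension one}

We turn to case (C). The force $-W'$ equals $\pm(\pi-x)$ on $(0,2\pi)$, and we split it as $-P_MW'+s_M$. Let $|x|$ denote the distance to $2\pi\ZZ$, and $\varpi(x)=\min(M,|x|^{-1})$. The classical bounds on the Dirichlet kernel give $|P_MW''|\le C\varpi$ and $|s_M|\le C\varpi/M$. For $|y|\le1/M$, it follows that
\begin{equation}\label{jump}
|s_M(x+y)-s_M(x)|\le C\,{\bf1}_{|x|\le|y|}+C|y|\,\varpi(x).
\end{equation}

We need two more properties of the labels. They hold with probability tending to one, for all $t\le T_*$, all $x$, and all intervals $I,I'$:
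\begin{equation}\label{count}
\frac1N\#\{i:(\bar x_i,\bar v_i)\in I\times I'\}\le C|I|\min(1,|I'|)+\frac PN,
\end{equation}
\begin{equation}\label{high}
\Big|\frac1N\sum_is_M(x-\bar x_i)\Big|\le P(NM)^{-1/2}.
\end{equation}
The first is Chernoff's bound on a grid, as $f\le C\la v\ra^{-2}$. For the second, we apply Bernstein's inequality on a grid to the trigonometric polynomial $s_M-s_N$. It is bounded, with variance $O(1/M)$ and mean $O(1/N)$. The part $s_N$ contributes $P/N$, by \eqref{count} and a dyadic summation. The same summation gives
\begin{equation}\label{dyadic}
\frac1N\sum_{i:\,\bar v_i\in I'}\varpi(x-\bar x_i)\le P\big(\min(1,|I'|)+M/N\big).
\end{equation}

By \eqref{Hoeffding}, we now have $\|Y[\nu]\|_\infty\le PN^{-1/2}$. By \eqref{count}, moving the particles from $\bar x_i$ to $x_i$ changes their field by at most $P\Delta$. Together with \eqref{high}, this gives
\begin{equation}\label{crude}
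\|E^N-E\|_\infty+\max_j|\dot\Delta_j|\le P\Delta .
\end{equation}
The only new term in \eqref{traj} is
$$\varepsilon_j(t)=\int_0^tJ(t,s,z_j)\,\frac1N\sum_is_M(x_j-x_i)\,ds .$$

\begin{lemma}\label{lem-1d}
As long as $\Delta\le N^{-1/3}$, we have $|\varepsilon_j|\le PM^{-1/3}\Delta$.
\end{lemma}

Let us first deduce Proposition \ref{prop-nonlin}. In \eqref{closed}, the $\varepsilon_j$ add to $\cR$ the term $\frac1N\sum_j(P_MW'')(x-\bar x_j)\varepsilon_j$. By \eqref{dyadic},
$$\|\cR\|_\infty\le PS^2\Delta^2+PM^{-1/3}\Delta .$$
Since $H^1\subset L^\infty$, \eqref{bdK} gives $\|\cK u\|_\infty\le P\|u\|$. Arguing as before, with $\Theta\le M^{1/12}$, we find
$$\Delta\le PM^{1/12}\big(N^{-1/2}+M^{-1/3}\Delta+S^2\Delta^2\big).$$
Hence $\Delta\le PM^{1/12}N^{-1/2}$ up to time $T_*$, and $\|u-U[\nu]\|\le PM^{-1/6}N^{-1/2}$. Assertion (1) follows from \eqref{crude}. So does the bound $\|(1-P_M)(E^N-E)\|_{H^{-1}}\le P\Delta/M$, which completes \eqref{linapprox}.

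\begin{proof}[Proof of Lemma \ref{lem-1d}]
Fix $j$, and put $r_i=\bar x_j-\bar x_i$ and $y_i=\Delta_j-\Delta_i$. By \eqref{high}, we may replace $s_M(x_j-x_i)$ by $B_i=s_M(r_i+y_i)-s_M(r_i)$. Let $\varphi$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. We set $\varphi_i=\varphi(M^{1/3}\dot r_i)$.

\medskip\noindent{\bf Case 1: slow pairs.} On the support of $1-\varphi_i$ we have $|\bar v_i-\bar v_j|\le2M^{-1/3}$. By \eqref{jump}, \eqref{count} and \eqref{dyadic},
$$\frac1N\sum_i|1-\varphi_i|\,|B_i|\le PM^{-1/3}\Delta .$$

\noindent{\bf Case 2: fast pairs.} On the support of $\varphi_i$, both $r_i$ and $r_i+y_i$ are locally strictly monotone, by \eqref{crude}. If $\Sigma$ is a periodic primitive of $s_M$, then for almost every such time
$$\dot r_iB_i=\frac d{ds}\big[\Sigma(r_i+y_i)-\Sigma(r_i)\big]-\dot y_i\,s_M(r_i+y_i).$$
We multiply by $J\varphi_i/\dot r_i$ and integrate by parts in $s$. There are no boundary terms, since $J(t,t)=0$ and $y_i(0)=0$. As $|\ddot r_i|\le C$, the multiplier and its derivative are at most $PM^{2/3}$. Moreover
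$$|\Sigma(r_i+y_i)-\Sigma(r_i)|+|\dot y_i\,s_M(r_i+y_i)|\le P\Delta\,\varpi(r_i)/M .$$
Averaging over $i$ with \eqref{dyadic} gives $PM^{-1/3}\Delta$ again.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Only assertions (2) and (3) are left, and by \eqref{linapprox} they reduce to statements on $U[\nu]$. Let $\ell$ be a bounded linear functional of the field, and $\psi(z)=\ell(U[\delta_z])$. By linearity, $\ell(U[h])=\int\psi\,dh$. Hence $\ell(U[\nu])$ is the centered average of the independent variables $\psi(z_j)$, and
\begin{equation}\label{dual}
{\rm Var}\,\psi(z_1)=\sup\Big\{|\ell(U[h])|^2:\ \int h=0,\ \|h\|_*\le1\Big\}.
\end{equation}

First take for $\ell(u)$ a component of $u_k(t)$, with $t\le T$. By \eqref{bdK} and Proposition \ref{prop-upper}, the supremum in \eqref{dual} is at most $e^{CT^{1/p}}$. Therefore
$$\mathbb E\int_0^T\|U[\nu]\|_{H^{-d}}^2\,dt\le CTN^{-1}e^{CT^{1/p}},$$
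and Markov's inequality gives (2).

Next take the functional of Proposition \ref{prop-lower}. By \eqref{dual}, the real or the imaginary part of $\psi(z_1)$ has standard deviation at least $\frac12e^{cT^{1/p}}$. By Proposition \ref{prop-upper}, we also have $|\psi|\le P\Theta S\le N^{1/4}$. The Berry-Esseen theorem yields
$$\sup_{b\in\mathbb C}\ \mathbb P\Big(|\ell(U[\nu])-b|\le2N^{-1/2}e^{cT^{1/p}/2}\Big)\le Ce^{-cT^{1/p}/2}+CN^{-1/4}\longrightarrow0 .$$
By \eqref{linapprox}, the same limit holds for $\ell(E^N-E)$, without the factor $2$. Taking $b=0$ proves (3), since $|\ell(E^N-E)|\le CT^{d+1}D_N(T)$.

Taking for $b$ the mean of $\ell(E^N-E)$ shows instead that ${\rm Var}\,\ell(E^N)\ge\frac12N^{-1}e^{cT^{1/p}}$. In cases (A) and (B) the particles are exchangeable, so that
$${\rm Var}\,\ell(E^N)\le CT^2\sup_{t\le T}\Big(\frac1N+\big|{\rm Cov}\big(e^{-ik_*\cdot x_1(t)},e^{-ik_*\cdot x_2(t)}\big)\big|\Big).$$
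This gives \eqref{cov}. \qed

\end{document}
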